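\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\interior}{int}

\title{Classification of Heegaard splittings up to homeomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm which decides whether two Heegaard splittings of closed orientable $3$-manifolds are homeomorphic. There is no restriction on the genus, on the manifolds, or on the splittings. Equivalently, the double coset problem for the handlebody subgroup of the mapping class group is solvable. In particular, one can decide whether a Heegaard splitting is reducible.
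\end{abstract}

\section{Introduction}

\subsection{The classification problem}

A surface separating a $3$-manifold is described by its two sides and by the map which glues them. To compare two such surfaces, one has to decide whether two gluing maps lie in the same double coset of the mapping class groups of the sides. Following Baroni \cite{Baroni}, we consider a class of surfaces to be classified once we have an algorithm which decides equivalence and an algorithm which lists one representative of each equivalence class.

Baroni classified the genus-two surfaces in $S^3$. Among the cases he considers, the one where both sides are handlebodies is the quickest, because Waldhausen \cite{WaldhausenS3} showed that there is only one such surface in each genus. In a general $3$-manifold this is the case in which the sides tell us nothing. It is the classification problem for Heegaard splittings, which goes back to Heegaard's thesis and to Alexander's address of 1932; see \cite{CGKsurvey}.

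Call two Heegaard splittings $V\cup W$ and $V'\cup W'$ of closed oriented $3$-manifolds \emph{equivalent} if an orientation-preserving homeomorphism between the manifolds sends $V$ to $V'$.

\begin{theorem*}
There is an algorithm which decides whether two Heegaard splittings of closed oriented $3$-manifolds are equivalent. There is also an algorithm which, given a closed oriented $3$-manifold and an integer $g$, returns a finite list containing exactly one representative of each equivalence class of genus-$g$ splittings.
\end{theorem*}

Equivalence classes of splittings of genus $g$ are the double cosets of the handlebody group $\mathcal H_g$ in the mapping class group of the closed surface of genus $g$. A splitting of genus $g\ge2$ is reducible exactly when the manifold is reducible or the splitting is a stabilisation of one of genus $g-1$. We therefore get the following; the second statement answers \cite[Problem 5]{Birman}.

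\begin{corollary*}
One can decide whether two mapping classes $f$ and $f'$ satisfy $f'\in\mathcal H_gf\mathcal H_g$. One can decide whether a Heegaard splitting of a closed orientable $3$-manifold is reducible, and whether it is stabilised.
\end{corollary*}

Lists containing \emph{at least} one representative of each class were constructed by Johannson \cite{Johannson} for Haken manifolds and by Li \cite{Li} for atoroidal ones; see also \cite{Lackenby}. The difficulty lies in removing the repetitions. Colding, Gabai and Ketover \cite{CGK} did so, up to isotopy, for irreducible splittings of non-Haken hyperbolic manifolds. Johnson \cite{Johnson} did so for manifolds with boundary which have a partially flat angled ideal triangulation. Both arguments rely on negative curvature, which bounds the area of a taut surface in terms of its genus. There is no such bound when the manifold contains an incompressible torus. We use area only in the hyperbolic pieces, and let homeomorphisms absorb the complexity elsewhere.

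We make no claim about the isotopy problem, nor about running times. For the six flat manifolds the algorithm consults a finite table, whose existence we prove but which we do not compute.

The paper is organised as follows. The rest of this section fixes notation and states the two main results that we quote. Section~\ref{sec:weak} shows that chains of weak reductions can be replaced by chains of amalgamations along incompressible surfaces, which can be handled by induction on the genus. Sections~\ref{sec:models} and~\ref{sec:families} prove that two small triangulations of a Heegaard splitting are joined by a chain of small triangulations and weak reductions. The first deals with handlebodies and circle bundles, and the second cuts an arbitrary manifold into such pieces. The outcome is Theorem~\ref{thm:models}, which may be taken on trust in Section~\ref{sec:algorithm}, where the algorithm is assembled.

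\subsection{Notation}

\step{Manifolds.}
\begin{itemize}
\item All $3$-manifolds are compact and oriented, and homeomorphisms preserve the orientation. We pass freely between the PL and smooth categories.
\item Surfaces in $3$-manifolds are two-sided unless we say otherwise, and may be disconnected. The genus of a surface is the sum of the genera of its components. Incompressible surfaces have no sphere components.
\item We write $K\tilde\times I$ for the twisted $I$-bundle over the Klein bottle.
\end{itemize}

\step{Splittings.}
\begin{itemize}
\item Let $\partial N=\partial_-N\sqcup\partial_+N$. A \emph{splitting} of $N$ is a surface which cuts each component of $N$ into a \emph{lower} and an \emph{upper} compression body, containing the components of $\partial_-N$ and $\partial_+N$ respectively. Spheres are allowed in $\partial N$. Two splittings are \emph{equivalent} if they are related by a homeomorphism which respects the sides and fixes $\partial N$ pointwise.
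\item A \emph{bubble} is a standard genus-one summand contained in a ball, so adding a bubble means stabilising.
\item If $N'$ is glued on top of $N$, we write $H*H'$ for the amalgamation of their splittings. It is well defined and associative up to isotopy; see \cite[Section 3]{Lackenby}.
\item A \emph{weak reduction} is a pair of disjoint essential curves, possibly parallel, which bound discs on opposite sides of the surface.
\end{itemize}

\step{Bounds.}
\begin{itemize}
\item The \emph{size} of a triangulation is its number of simplices.
\item A quantity is \emph{bounded} if it is at most a number which can be computed from the data in play. These are a triangulation of the ambient manifold, a bound on the genus, and a bound on the size of any given objects. A PL object is bounded if it is simplicial in a triangulation of bounded size.
\item There are finitely many triangulated objects of each size. If each of them is known to admit some further structure, such as a fibration, an isotopy or a common subdivision, then a search finds one, so that structure may be taken to be bounded. We use this without comment.
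\end{itemize}

\subsection{Results from the literature}

We use geometrisation, together with the algorithms which compute the geometric decomposition and the hyperbolic structures and which solve the homeomorphism problem \cite{Kuperberg}. The following is due to Scharlemann \cite{Scharlemann} and to Freedman and Scharlemann \cite{FS}.

\begin{theorem}\label{thm:haken}
Let $H$ be a splitting of $N$, and let $E$ be a union of disjoint essential discs and spheres in $N$.
\begin{enumerate}
\item After an isotopy of $H$, the surface $E$ is \emph{aligned} with $H$: each component meets $H$ in at most one circle, and cutting along $E$ induces a splitting of the resulting manifold.
\item Two isotopic surfaces $E$ which are aligned with $H$ are related by a sequence of isotopies through aligned surfaces, moves which pass a bubble through $E$, and eyeglass twists. The last are ambient isotopies, supported in $\interior N$, which return $H$ to itself.
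\end{enumerate}
\end{theorem}

We also need the Simon--Smith min-max theorem with Ketover's genus bound; see \cite[Section 2]{CGK}, \cite[Section 3]{CGKsurvey} and \cite{Ketover}.

\begin{theorem}\label{thm:minmax}
Let $(\Sigma_p)_{p\in[0,1]^k}$ be a smooth family of closed surfaces of genus $g$ in a closed Riemannian $3$-manifold. Let $W$ be the infimum of $\max_p\area(\psi_p(\Sigma_p))$ over the smooth families of diffeomorphisms $\psi_p$ which are isotopic to the identity relative to $p\in\partial[0,1]^k$. Suppose that $W>\area(\Sigma_p)$ for all $p\in\partial[0,1]^k$. Then $W=\sum n_i\area(\Gamma_i)$, where the $n_i$ are positive integers and the $\Gamma_i$ are embedded, possibly one-sided, minimal surfaces with $-\sum n_i\chi(\Gamma_i)\le2g$.
\end{theorem}

\section{Weak reductions}\label{sec:weak}

\subsection{Cuts}

In this section $N\ne S^3$ is irreducible with incompressible boundary, and $S$ is a splitting of genus $g\ge2$. Casson and Gordon \cite{CassonGordon} showed that a weak reduction of $S$ leads to an incompressible surface or to a bubble. We need a one-parameter version of this fact. It is close in spirit to Bachman's sequences of generalised splittings \cite{BachmanGordon}, but Theorem~\ref{thm:haken} makes the proof short.

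\begin{definition}
A \emph{cut} consists of:
\begin{itemize}
\item a closed surface $F$, possibly empty and possibly with sphere components, dividing $N$ into a lower part containing $\partial_-N$ and an upper part containing $\partial_+N$;
\item splittings $H_-$ and $H_+$ of the two parts, called \emph{labels};
\item an integer $k\ge0$ such that $H_-*H_+$, with $k$ bubbles added, is isotopic to $S$.
\end{itemize}
Cuts are considered up to isotopy. A cut is \emph{admissible} if every component of its labels has genus less than $g$.
\end{definition}

A \emph{double cut} is defined in the same way, with two disjoint surfaces whose lower parts are nested, and with three labels. Amalgamating across either surface gives a cut; these two cuts are its \emph{faces}. A \emph{transfer} removes a bubble from a label and increases $k$ by one. Two admissible cuts are \emph{adjacent} if they are the faces of a double cut or differ by a transfer. Note that $F$ always has genus at most $g$.

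Let $\mathcal D$ and $\mathcal E$ be non-empty disjoint systems of lower and upper compression discs for $S$. Compressing along $\mathcal D\cup\mathcal E$, along $\mathcal D$ and along $\mathcal E$ gives the surface and the two labels of an admissible cut. Adding a disc to either system gives an adjacent cut. In particular, a weak reduction determines an admissible cut, and disjoint weak reductions determine cuts which are joined by a path of adjacent cuts.

Next, let $E$ be a compression disc for $F$, say in the upper part, with interior disjoint from $F$. A regular neighbourhood of $F\cup E$ in the upper part has a trivial splitting $\tau$. By Theorem~\ref{thm:haken} we can write $H_+=\tau*H'$. Compressing $F$ along $E$ and taking the labels $H_-*\tau$ and $H'$ gives a new cut, which we call a \emph{descent}. It is adjacent to the old cut. It is admissible if the old one is, since $H_-*\tau$ is the same surface as $H_-$ and $H'$ is a compression of $H_+$. A descent strictly decreases
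\[
\mu(F)=\sum(2\operatorname{genus}(F_i)-1),
\]
where the sum is over the components of $F$ which are not spheres.

Call a cut \emph{terminal} if all of these components are incompressible in $N$. An innermost disc argument shows that every non-terminal cut has a descent. The spheres of a terminal cut bound balls, which meet $F$ only in other spheres. Inside a maximal such ball the labels amalgamate to a collection of bubbles \cite{WaldhausenS3}. We may therefore erase the spheres in these balls and add the number of these bubbles to $k$. We call the result a \emph{reduced} cut; its surface is incompressible.

\subsection{Chains of cuts}

\begin{proposition}\label{prop:cuts}
Let two weak reductions of $S$ be joined by a sequence of weak reductions in which consecutive terms are disjoint. Choose for each of the two a reduced cut obtained from it by descents. These are joined by a path of admissible reduced cuts, in which all the double cuts have incompressible surfaces.
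\end{proposition}

\begin{proof}
\step{Comparing descents.} We claim that any two descents of an admissible cut $X$ are joined by a path on which $\mu<\mu(X)$. Let $E_1$ and $E_2$ be their discs.

If $E_1=E_2$, we apply the second part of Theorem~\ref{thm:haken}. Isotopies through aligned discs and eyeglass twists change the descent by an isotopy. Passing a bubble through the disc is a transfer followed by an inverse transfer.

If the discs lie on opposite sides of $F$, then the two descents are the faces of a double cut.

If they are disjoint and on the same side, align both at once. Compressing along both gives an admissible cut which is adjacent to a descent along $E_1$ and to a descent along $E_2$, and we conclude by the first case.

Finally, any two compression discs on the same side are joined by a sequence in which consecutive discs are disjoint, by surgery along innermost circles and outermost arcs. This proves the claim.

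\step{Descending along an edge.} Let $Y$ be adjacent to a non-terminal cut $X$. We claim that after finitely many descents, possibly none, $Y$ becomes adjacent to a descent of $X$.

If $X$ and $Y$ differ by a transfer, we perform the same descent on both, away from the bubble. Otherwise they are the faces of a double cut. The union of its two surfaces has a compression disc whose interior misses both. Performing the corresponding descent in the double cut replaces one face by a descent of it, and leaves the other face unchanged. We repeat this until the face which changes is $X$.

\step{Removing non-terminal cuts.} Before their spheres are erased, the two chosen cuts are terminal and are joined by a path of admissible cuts. Give a cut height $0$ if it is terminal, and height $\mu$ otherwise. Suppose that $X$ has maximal height on the path, and that this height is positive. By the two claims we can bypass $X$ through cuts of smaller height. Here we use that a terminal neighbour has no descents, and that a non-terminal neighbour has $\mu\le\mu(X)$. After finitely many such steps all the cuts on the path are terminal.

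\step{Erasing spheres.} Cuts which differ by a transfer reduce to cuts which are equal or differ by a transfer. Given a double cut with terminal faces, erase the spheres of both of its surfaces. Each face of the result is obtained from the reduction of the corresponding old face by transferring the bubbles that lay in the balls bounded by the other surface. Transfers preserve admissibility, so we obtain the required path.
\end{proof}

\section{Models of a surface}\label{sec:models}

\subsection{Rationale}

Throughout this section, $M$ is closed and irreducible, and $S\subset M$ is a co-oriented closed surface of genus at most $g$, no component of which lies in a ball. We want to join two triangulations of $(M,S)$ by a chain of bounded triangulations and weak reductions.

The basic tool is the labelling argument of Rubinstein and Scharlemann \cite{RS}. We move an auxiliary surface across $S$, and record on which side it reveals a compression disc. As in Bachman's topological index theory \cite{BachmanIndex}, we then cut along the auxiliary surface and repeat. To make the repetition work, we phrase the argument as the vanishing of a certain sum along closed walks in a graph.

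\subsection{The graph of discs and models}

A \emph{simplification} of $S$ is a finite sequence of ambient isotopies, surgeries along discs whose boundary is trivial in the surface, and deletions of sphere components. We also use this name for the resulting surface $S'$, and we ignore the order in which disjoint surgeries are performed. Each surgery splits off a sphere, and otherwise amounts to an isotopy across a ball. Thus, apart from its spheres, $S'$ comes with an isotopy to $S$, which we use to identify their curves and their complementary regions.

Reading the sequence backwards, $S$ is obtained from $S'$ by adding small spheres and thin tubes. A surface in general position with respect to $S'$ may therefore be regarded as being in general position with respect to $S$; the intersection only gains small circles which are trivial in both.

\begin{definition}
A \emph{model} is a simplification $S'$ together with a triangulation of $M$ having $S'$ as a subcomplex. A \emph{disc} is a simplification $S'$ together with a compression disc for it, with essential boundary. A disc is \emph{red} if it lies on the lower side of $S'$ and \emph{blue} otherwise.

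The vertices of the graph $\Gamma_n$ are the discs and the models of size at most $n$, up to isotopy. There is an edge between:
\begin{itemize}
\item two disjoint discs for the same simplification;
\item a model and a subdivision of it;
\item a model and a disc which is a subcomplex of it;
\item a vertex and the result of one more surgery or deletion, provided that this misses the compression disc in the case of a disc, and is simplicial in the case of a model.
\end{itemize}
\end{definition}

Let $Q_n$ be the set of weak reductions of $S$ and models of size at most $n$, modulo the equivalence relation generated by the following identifications:
\begin{itemize}
\item two models joined by an edge;
\item two disjoint weak reductions;
\item a model and a weak reduction whose discs are subcomplexes of it.
\end{itemize}
Each edge of $\Gamma_n$ has a \emph{weight} in the $\ZZ/2$-vector space with basis $Q_n$. An edge between a blue disc and a model has as its weight the class of the model. An edge between a blue disc and a red disc has as its weight the class of their weak reduction. All other edges have weight zero. The weight of a walk is the sum of the weights of its edges.

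By the definition of $Q_n$, every triangle has weight zero. So does every square formed by an edge and its image under a subdivision or a further simplification. We call these \emph{trivial cycles}.

We will consider graphs $\Gamma'_n$ defined by imposing conditions on the vertices of $\Gamma_n$. We treat the natural maps between them as inclusions, and we suppress the index $n$ when it only changes by a computable amount.

\begin{definition}
Such a graph $\Gamma'$ is \emph{good} if there is a computable function $f$ such that:
\begin{enumerate}
\item $\Gamma'_{f(0)}$ is non-empty;
\item any two vertices of $\Gamma'_n$ are joined in $\Gamma'_{f(n)}$;
\item every closed walk in $\Gamma'_n$ has weight zero over $Q_{f(n)}$.
\end{enumerate}
When we say that a class of graphs is good, we mean that $f$ can be chosen uniformly.
\end{definition}

Suppose that a good graph $\Gamma_\sigma$ is assigned to each simplex $\sigma$ of a complex, with $\Gamma_\sigma\subset\Gamma_\tau$ whenever $\tau$ is a face of $\sigma$. A walk is \emph{carried} by an edge path in the complex if it is obtained by choosing a vertex of $\Gamma_e$ for each edge $e$, and joining consecutive choices in the graph $\Gamma_v$ of the vertex $v$ between them. Every edge path carries a walk whose models are bounded.

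\begin{lemma}\label{lem:gluing}
Suppose that the complex is a compact surface, and that each boundary circle carries a closed walk whose models are bounded. Then these walks have total weight zero over $Q_b$, for some bounded $b$.
\end{lemma}

\begin{proof}
Choose a vertex of $\Gamma_\sigma$ for each triangle $\sigma$. For each edge $e$, join in $\Gamma_e$ the vertices chosen on its two sides. If $e$ lies in the boundary, one of these is the vertex of the given walk. Around each vertex $v$ of the surface we obtain a closed walk in $\Gamma_v$, which has weight zero. In the sum of these walks, every new edge occurs twice.
\end{proof}

\subsection{Frames}

\begin{definition}
A \emph{frame} consists of a simplification $\Sigma$, a compact $3$-dimensional submanifold $O\subset M$, and a \emph{marking}, that is, a triangulation of $M\setminus\interior O$ in which the part of $\Sigma$ lying there is a subcomplex. Its size is the least size of an extension of the marking to $M$. The components of $O$ are its \emph{pieces}.

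The graph of the frame consists of the vertices whose simplification is obtained from $\Sigma$ inside $O$. Its discs must lie in $O$, and its models must subdivide the marking.
\end{definition}

\begin{lemma}\label{lem:markings}
Fix $\Sigma$, $O$ and a class of markings which contains a bounded one, and suppose that the corresponding frames have good graphs. Suppose also that any two markings of size at most $n$ are joined by a sequence of bounded markings, in which consecutive terms have a bounded common subdivision. Then the union of the graphs is good.
\end{lemma}

\begin{proof}
The graphs of consecutive markings both contain the graph of their common subdivision, so the union is connected. If there are no discs, then all weights vanish.

Otherwise fix a disc $u$, which belongs to all the graphs. In each graph, the weight of a walk from $u$ to a vertex $v$ depends only on $v$. If $v$ is a disc, this weight is the same for consecutive markings, and hence for all markings. If $v$ is a model, the weight can be computed using the marking induced by $v$ itself. Hence it is a well-defined function of $v$ on the union, and closed walks have weight zero.
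\end{proof}

Frames arise by cutting along a $2$-complex $X$ in general position. We either take $X$ inside the pieces of a given frame, and work in the graph of that frame, or take $X\subset M$ and $\Sigma=S$.

Define $\Gamma(X)$ as follows. We allow only surgeries along discs which lie in a face of $X$ or miss $X$, isotopies which preserve $X$, and deletions of spheres which miss $X$. Discs must miss $X$, and models must have $X$ as a subcomplex. If $X\subset X'$, then $\Gamma(X')\subset\Gamma(X)$.

Consider the circles of $\Sigma\cap X$ which bound discs in faces of $X$. Surger along innermost ones which are trivial in $\Sigma$ for as long as possible, delete the spheres missing $X$, and call the result $\Sigma_X$. Any vertex of $\Gamma(X)$ can be changed by completing these surgeries, and this changes closed walks only by trivial cycles. There are two cases.
\begin{itemize}
\item If some of these circles remain, then an innermost one bounds a compression disc for $\Sigma_X$, and we call $X$ \emph{conical}. A parallel copy of this disc misses any given disc of $\Gamma(X)$, and is a subcomplex of a bounded subdivision of any given model. Coning to it decomposes every closed walk into trivial cycles. Hence $\Gamma(X)$ is good.
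\item Otherwise, removing a thin neighbourhood of $X$ gives a new frame with surface $\Sigma_X$. Up to trivial cycles, $\Gamma(X)$ is the union of the graphs of this frame over its markings.
\end{itemize}

\subsection{Handlebodies and circle bundles}

\begin{proposition}\label{prop:frames}
Frames of bounded size whose pieces are handlebodies, or circle bundles over surfaces with non-empty boundary, have good graphs.
\end{proposition}

\begin{proof}
Order the possible pieces as follows: first the handlebodies, by genus, and then the bundles over surfaces $F$ other than the disc, by $b_1(F)$. At each step we replace one piece by a bounded number of smaller pieces. This is a well-founded recursion, and it defines the function $f$.

\step{Balls.} Suppose that all the pieces are balls, and let $X$ be a union of spheres parallel to their boundaries. Every vertex of the graph lies in $\Gamma(X)$ after an isotopy and a subdivision, so we are done if $X$ is conical. Otherwise, the parts of $\Sigma$ inside $X$ are cut off as closed surfaces lying in balls, and are therefore spheres. There are then no discs, and every model simplifies to one which meets the pieces in standard discs. Two bounded models of this kind are joined by a bounded path.

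\step{The inductive step.} Let $Z$ be a piece which is not a ball. Below we choose a class of properly embedded surfaces in $Z$, called \emph{sheets}, and a set of moves which connects any two of them. The moves are isotopies and, in the case of a bundle, exchanges of a sheet for a disjoint one.

A generic family of sheets with at most two parameters can be discretised as follows. Each member has a thin bicollar, whose leaves have at most two tangencies with $\Sigma$. Tile the parameter space by small bricks, with at most three meeting at a point. Give each brick a leaf transverse to $\Sigma$, so that adjacent bricks get disjoint leaves. At an exchange, give the brick a leaf for each of the two sheets. Every simplex of the nerve of the tiling then has a \emph{system} $X$, consisting of at most six disjoint sheets. We will assign good graphs to these systems. Granting this, let us prove that the graph of the frame is good.

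It is clearly non-empty. For every model, choose a sheet which is a subcomplex of a bounded subdivision. For every disc, choose a sheet which misses it. A path of sheets carries a walk, so the graph is connected.

Now consider a closed walk. We first construct a loop of sheets which carries it, up to trivial cycles. For an edge between two models, join their sheets by a bounded sequence of moves. For an edge between a model and a disc, move the sheet of the model off the disc by a bounded isotopy. Along these paths all the systems are subcomplexes of bounded subdivisions of the model. For an edge between two discs, take a sheet missing both.

It remains to join two sheets which miss a given disc $D$. Take any path between them. Near $D$ the surface is a tube with meridian disc $D$, and we may shrink this tube towards its core arc by an ambient isotopy. If the tube is thin enough then, by general position and compactness, every system along the path misses some meridian disc of the tube. The path therefore carries a walk through parallel copies of $D$.

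If the graph has no discs, then all weights vanish. Otherwise fix a disc $D$ and, once again, shrink its tube. Applying the inverse of this isotopy to our loop of sheets gives a family parametrised by an annulus. One boundary circle carries the given walk. The other carries a walk through parallel copies of $D$, which has weight zero. By Lemma~\ref{lem:gluing}, the given walk has weight zero too.

\step{Handlebodies.} If $Z$ is a handlebody, fix a bounded non-separating meridian curve. The sheets are the discs which it bounds, and they are all isotopic. If a system $X$ is not conical, then $\Sigma_X\cap X$ consists of a bounded number of arcs. The new frame is therefore bounded, and its marking is determined up to bounded subdivision. It replaces $Z$ by balls and a handlebody of smaller genus. Hence $\Gamma(X)$ is good by induction.

\step{Bundles: the sheets.} Let $Z$ be a bundle over $F$, and fix a bounded fibration of $\partial Z$ which extends to $Z$. The extension is unique up to isotopy relative to the boundary \cite[Lemma VI.19]{Jaco}. The sheets are the annuli which are bounded by fibres and are isotopic to the preimage of a non-separating arc of $F$. Isotopies may move the boundary through fibres. We may exchange a sheet for a disjoint one if the union of the two arcs does not separate $F$.

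These moves connect all sheets. Indeed, suppose that two non-separating arcs intersect. Surgery of one along an end of the other gives two arcs with fewer intersections. Their sum is non-zero in $H_1(F,\partial F;\ZZ/2)$, so one of them is non-separating. We may thus assume that the arcs are disjoint. If their union separates and they are not parallel, then one of the two complementary regions is not a disc. This region contains a non-separating arc with endpoints on $\partial F$, which can be exchanged with both.

\step{Bundles: winding.} Let $X$ be a non-conical system. Then $\Sigma_X\cap X$ consists of a bounded number of arcs and an arbitrary number of circles, which we may take to be fibres. An arc joining the two ends of an annulus may wind many times in the direction of the fibre.

Parallel annuli of $X$ lie in a thin bicollar of one annulus, which meets $\Sigma$ in a graph with at most two singular points. Their arcs run at most twice over each edge of this graph, so their windings agree up to a bounded error. The sections of $Z$ with given boundary values form a torsor over $H^1(F,\partial F)$, with coefficients twisted by the orientation of the fibre. Hence the windings over arcs whose union does not separate can be changed independently. We choose a section for which all the windings are bounded.

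\step{Bundles: long annuli.} Cut $\Sigma_X\cap Z$ along $X$. Call a component \emph{passive} if it is an annulus bounded by two circles in the interior of $X$, and \emph{active} otherwise. The surface $\Sigma_X\cap Z$ has bounded genus and a bounded number of boundary curves, and no fibre bounds a disc in $Z$. Counting Euler characteristics, we see that there is a bounded number of active components, with a bounded number of boundary curves in total.

The passive annuli are incompressible and bounded by fibres. After an isotopy of the fibration, they are vertical. Cut $Z$ along $X$ and along the passive annuli, keep the regions which contain active components, and shrink these slightly. Call the result $O_X$. It has a bounded number of components, each of which is a bundle over a surface with smaller $b_1$ than $F$.

A compression disc missing $X$ can be isotoped into $O_X$, unless it lies in another piece. A surgery missing $X$ whose curve lies in a passive annulus only changes that annulus by an isotopy. Thus, as far as discs and simplifications are concerned, we may replace the complement of $X$ by $O_X$.

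Outside $O_X$ the surface $\Sigma_X\cap Z$ is vertical, except in a thin neighbourhood of $\partial Z$ and of the part $X^\circ$ of $X$ which contains the arcs. Here $X^\circ$ consists of the annuli which have an arc joining their two ends, and of collars of the two ends of the other annuli. The vertical part lies over a $1$-manifold in $F$. This has a bounded number of endpoints, and at most $g$ closed components.

Let $\Lambda\subset F$ be the union of this $1$-manifold with the projections of $\partial O_X$, $X^\circ$ and $\partial Z$. It is a graph with a bounded number of edges, so it becomes bounded after a homeomorphism of $F$ fixing the boundary. Together with our choice of section, this shows that replacing $Z$ by $O_X$ gives a frame of bounded size.

Accordingly, we enlarge $\Gamma(X)$ by asking only that $O_X$ and $X^\circ$, rather than all of $X$, be subcomplexes of the models. A bounded model having $X$ as a subcomplex satisfies this condition after a bounded subdivision.

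If $X\subset X'$, then a passive annulus for $X$ misses $\partial Z$, so it meets $X'$ only in circles. After simplification it is a union of passive annuli for $X'$, and hence $O_{X'}\subset O_X$. The preceding argument therefore applies to all the terms of an increasing chain of systems at once. We pass to the barycentric subdivision of the nerve, whose simplices are such chains. To a chain we assign the graph of its largest system, with the requirement that the models satisfy the above condition for every term. These graphs have the inclusions needed for Lemma~\ref{lem:gluing}.

\step{Bundles: markings.} By induction and Lemma~\ref{lem:markings}, it only remains to connect two bounded markings which extend the given one outside $Z$. There are finitely many combinatorial types of bounded triangulations of $Z$ which extend them. Two triangulations of the same type differ by a homeomorphism of $Z$ which fixes $\partial Z$ and preserves both the preimage of $\Lambda$ and the surface outside $O_X$.

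Such a homeomorphism is isotopic to a fibre-preserving one. It is then described by a homeomorphism of $(F,\Lambda)$ and by a change of section. The requirement that it preserve the arcs amounts to finitely many choices, each followed by linear equations on the change of section; compare \cite[Section 2.3]{Baroni}. We can therefore decide whether two types are related in this way and, if they are, construct a homeomorphism between them. For the same reason we can compute generators of the symmetry group of each type. They come from the finitely many symmetries of $\Lambda$, the standard generators of the mapping class groups of its complementary regions, and a basis of the solutions of the linear equations. Writing the difference of the two markings as a word in these generators gives the required sequence.
\end{proof}

\section{Families of surfaces}\label{sec:families}

\subsection{Rationale}

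Call a closed irreducible $3$-manifold \emph{exceptional} if it is $S^3$, a lens space, or flat. This section proves the following.

\begin{theorem}\label{thm:models}
Let $M$ be closed, irreducible and not exceptional. Let $N\subset M$ be a connected submanifold whose boundary, possibly empty, is incompressible in $M$. Given integers $g$ and $n$, one can compute $b$ with the following properties.
\begin{enumerate}
\item Every incompressible closed surface in $M$ of genus at most $g$ has a model of size at most $b$. Any two of its models of size at most $n$ are joined by a path of models in $\Gamma_b$.
\item Every splitting of $N$ of genus $g$ which compresses to both sides has a weak reduction or a model of size at most $b$. Any two of its models of size at most $n$ are equal in $Q_b$.
\end{enumerate}
\end{theorem}

The plan is to cut $M$ into pieces covered by Proposition~\ref{prop:frames}, in a way which is controlled over a two-parameter family of surfaces. Choose a compact core $C$ of the hyperbolic pieces of $M$. By a \emph{Seifert piece} we mean a Seifert piece of the JSJ decomposition other than $K\tilde\times I$, or $M$ itself if it is Seifert fibred and not a prism manifold.

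A \emph{neck} is a region $T^2\times(0,1)$, and the tori $T^2\times\{r\}$ are its \emph{levels}. Each end of a neck is of one of three kinds, and has one or two \emph{distinguished slopes}:
\begin{itemize}
\item a vertical torus in a Seifert piece, with the slope of the fibre;
\item a circle to which the levels shrink, with the slope of the meridian;
\item a Klein bottle to which the levels shrink, with the slopes of the two fibrations of $K\tilde\times I$.
\end{itemize}
We choose disjoint necks as follows. There is one across each JSJ torus between two non-hyperbolic pieces, and one around each exceptional fibre of a Seifert piece. If $M$ is itself a Seifert piece without exceptional fibres, we put one around a regular fibre. A prism manifold has a single neck, running from a circle to a Klein bottle. In all these cases, no slope is distinguished at both ends. Finally, we regard a torus bundle with Anosov monodromy as a single circular neck, with no Seifert pieces.

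If we remove $C$ and cut along at least one level in each neck, then all the remaining pieces are circle bundles over surfaces with boundary.

Every homeomorphism of $M$ is isotopic to an \emph{adapted} one, which is an isometry on $C$ and its collar, preserves the fibrations of the Seifert pieces, and sends levels to levels. This follows from Mostow--Prasad rigidity, from \cite{WaldhausenHaken}, and from the uniqueness up to isotopy of the JSJ decomposition, of the fibrations, and of the Klein bottle in a prism manifold \cite{Jaco,Scott,BoileauOtal,McCullough}.

\subsection{Hyperbolic pieces}

Assume that $C$ is non-empty. We cannot bound the area of a family in all of $M$. Instead we shrink the complement of $C$ and follow the min-max value, in the manner of Struwe's monotonicity trick \cite{Struwe}.

By Leeb's construction \cite{Leeb}, $M$ has a metric $g_0$ of non-positive curvature with the following form. It is hyperbolic on $C$ and on a collar, where it is $dz^2/z^2+z^2g_T$ with $z\in[1/2,1]$. Beyond the collar there is a region $T^2\times I$ on which it is invariant under the translations of the torus, and which ends in a flat product.

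We define metrics $g_t$ for $t\ge0$. Choose a smooth non-decreasing function $\lambda(z)\le z$ which vanishes near $1/2$ and equals $z$ near $1$. Keep the metric on $C$. On the collar use $dy^2/y^2+y^2g_T$, where
\[
y=(1-e^{-t})\lambda(z)+e^{-t}z.
\]
On $T^2\times I$ scale the tori by $e^{-t}$. Scale the rest of $M$ by $e^{-t}$, interpolating the transverse direction in the flat products. Let $C^+$ be the union of $C$ and the collar. Then, for an absolute constant $c$:
\begin{itemize}
\item $g_t$ has non-positive curvature, and is hyperbolic on $C^+$;
\item the area form of any plane satisfies $\partial_t\log dA\le c$ on $C^+$, and $\partial_t\log dA\le-1$ elsewhere;
\item $\area_{t'}\le c\cdot\area_t$ whenever $t'\ge t$.
\end{itemize}

\begin{lemma}\label{lem:area}
Consider a smooth family of closed surfaces of genus at most $g$, parametrised by $[0,1]^k$. Suppose that the surfaces on the boundary have $g_t$-area at most $B$ for all large $t$. The family can be deformed by isotopies, relative to the boundary, so that for all large $t$ the areas of its surfaces are bounded in terms of $B$ and $g$.
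\end{lemma}

\begin{proof}
Let $W(t)$ be the min-max value for $g_t$. Suppose that the hypothesis holds for $t\ge t_0$, and choose $T$ with $e^{-T/2}W(t_0)<1$. We may perturb the path of metrics over $[t_0,t_0+T]$, by an arbitrarily small amount, so that for almost every $t$ all embedded minimal surfaces are non-degenerate. This follows from White's theorem \cite{White}; see the proof of \cite[Lemma 2]{MNS}, from which we also borrow the next step.

Non-degenerate minimal surfaces lie on countably many smooth branches, and $W$ is Lipschitz. Two Lipschitz functions have the same derivative at almost every point where they agree. Hence, for almost every $t$ with $W(t)>B+1$, the derivative $W'(t)$ is the derivative of the total area of the minimal surfaces given by Theorem~\ref{thm:minmax}. By minimality, this derivative may be computed with the surfaces held fixed.

By the Gauss equation and the Gauss--Bonnet theorem, these surfaces have total area at most $4\pi g+\delta W$ in $C^+$. Here $\delta$ accounts for the perturbation, and is as small as we please. Therefore
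\[
W'\le(c+1)(4\pi g+\delta W)-W+\delta W\le4\pi g(c+1)-W/2.
\]
It follows that $W(t_0+T)\le B+8\pi g(c+1)+3$. Take a nearly optimal family, and use the third property of the metrics.
\end{proof}

For a single incompressible surface there is no need for min-max. Minimising $g_0$-area in its isotopy class \cite{MSY} gives a representative whose area in $C^+$ is at most $4\pi g+1$.

Write a family as $\theta_p(S)$, where $\theta_p$ is a family of ambient isotopies. Tile the parameter space by small bricks, and choose a point $p$ in each. When we assign a $2$-complex to a brick, we pull it back by $\theta_p$, so that it can be compared with the fixed surface $S$ and with the complexes of the adjacent bricks.

\begin{lemma}\label{lem:overlay}
Suppose that a family with at most two parameters has bounded area in $C^+$. For a fine enough tiling, one can assign to each brick the $2$-skeleton of a triangulation of a copy of $C$, with the following properties. For any set of mutually adjacent bricks, the union of their complexes has a bounded cell structure whose faces are discs and whose edges meet $S$ a bounded number of times. Its complement consists of handlebodies and of a copy of $M\setminus C$.
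\end{lemma}

\begin{proof}
Triangulate $C$ by small geodesic tetrahedra, so that its boundary is a graph over the horospherical tori. For each brick independently, move each vertex to a uniformly random point of a tiny ball. In a union of at most three such complexes, subdivide each triangle along the planes of the triangles of the other complexes which meet it.

The number of cells is bounded, and the faces are convex. Every complementary region inside the union of the cores is convex or, near the boundary, meets each vertical line of the cusp in an interval. It is therefore a handlebody. The boundary of the union is again a graph over the tori.

Each edge lies on the geodesic through two random points, or on the intersection of two independent random planes. In both cases the law of this geodesic has bounded density with respect to the invariant measure on geodesics. By the Crofton formula, the expected number of intersections of the edges with the surface is bounded. By Markov's inequality, the actual number is bounded with probability at least $1-10^{-3}$.

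As the bricks become small, the differences between the maps $\theta_p$ of adjacent bricks tend to the identity. The probability that they change the cell structure or the number of intersections tends to zero, uniformly by compactness. Each bad event involves at most three bricks, and each brick is involved in at most thirteen events. The Lov\'asz local lemma gives a choice which avoids all of them.
\end{proof}

\subsection{Seifert pieces}

The next lemma uses the idea behind the combinatorial argument of Almgren and Pitts: improvements with disjoint supports can be made simultaneously.

\begin{lemma}\label{lem:fibres}
Consider a compact family of closed surfaces of genus at most $g$, and finitely many vertical tori in a Seifert piece $Z$. There is a single ambient isotopy, supported in $Z$, after which the following holds. For each surface of the family, each torus contains a fibre which meets the surface transversely in a bounded number of points. The isotopy may be chosen to fix any given finite set of regular fibres.
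\end{lemma}

\begin{proof}
\step{One surface.} Let $\ell$ be a regular fibre. Choose a wedge of $m$ loops in the base, at the point under $\ell$, such that each complementary region is a collar of a boundary circle or a disc with one cone point. If there are no cone points and no boundary, take a single disc, with a point of order $1$. Let $\alpha_j$ be the orders of these points. The orbifold Euler characteristic of the base is
\[
\chi=1-m+\sum_j\frac1{\alpha_j}.
\]

Suppose that a surface meets $\ell$ in $w>0$ points, and that none of its arcs in the $m$ annuli over the loops returns to the end where it started. Surger the surface along the trivial circles in these annuli, and keep the components which meet $\ell$. The result has Euler characteristic at least $-2g$, and meets each annulus in $w$ arcs.

In the boundary of each complementary region, these arcs form essential curves of total degree $w$ over the base. Such a curve can bound a disc in the region only if it is a meridian of one of the solid tori. The $j$-th solid torus contains at most $w/\alpha_j$ such discs. Hence $-2g\le w\chi$, which bounds $w$ when $\chi<0$.

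If $\chi\ge0$, then $Z=M$ has non-zero Euler number, and its base is Euclidean or has cone points $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. There is no horizontal surface, so for some $j$ the curves are not meridians. Then $-2g\le w(\chi-1/\alpha_j)$, and the right-hand factor is negative in each case.

We have found a bounded $w_0$ with the following property. If $w>w_0$, then one of the annuli contains a returning arc. Pushing $\ell$ across the bigon cut off by an innermost such arc decreases $w$.

\step{The family.} By compactness, we can cover the parameter space by finitely many compact sets, each equipped with a fibre which meets the corresponding surfaces transversely in a constant number of points. We take these fibres to be distinct.

Suppose that, for a set $U$ with fibre $\ell$, this number is $w>w_0$. Choose the loops to avoid all the other fibres in use. For every parameter in $U$ we get a bigon, which also works for the nearby parameters. Take finitely many bigons which work over a cover $U_1,\dots,U_r$ of $U$.

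Place these bigons in distinct parallel copies of the annuli. Let $\ell_i$ be a fibre very close to $\ell$ in the $i$-th copy, and attach the $i$-th bigon to $\ell_i$ instead of $\ell$. The bigons are now disjoint from each other and from all the other fibres. A single ambient isotopy therefore pushes each $\ell_i$ across its bigon, and fixes the other fibres. Apply its inverse to the whole family. We can then replace $(U,\ell)$ by the pairs $(U_i,\ell_i)$, for which the number of intersections is smaller than $w$. Nothing changes for the other pairs.

After finitely many such steps, all the numbers are at most $w_0$. Finally, replace each fibre by several nearby fibres, one for each of the given tori. Move them into these tori by an isotopy covering an isotopy of the base, and apply the same isotopy to the family.
\end{proof}

\subsection{Necks}

Fix coordinates on each neck. The \emph{norm} of a level transverse to a surface is the number of intersection curves which are essential in the torus, multiplied by the length of their slope. The following argument is related to that of Cooper and Scharlemann \cite{CS}.

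\begin{lemma}\label{lem:necks}
Consider a generic family with at most two parameters, which satisfies the conclusion of Lemma~\ref{lem:fibres} on the vertical ends of the necks. For each surface of the family, each non-circular neck has a transverse level of bounded norm.
\end{lemma}

\begin{proof}
We may assume that every transverse level contains an essential curve. The curves on the two sides of a level with a single critical point are disjoint up to isotopy. Hence the slope can change only at a level with two or more critical points. By genericity there are at most two such levels, and each has at most three critical points.

If the slope does change, then all the essential curves on both sides run along the singular components of the level. These form a graph with a bounded number of edges. Hence there is a bounded number of essential curves on each side, and the two slopes have bounded intersection number.

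Near an end which is a circle, the slope is the meridian. Near a Klein bottle, either the slope is distinguished, or all the essential curves run along a bounded singular graph in the Klein bottle. In the second case the norm is bounded, because the Klein bottle has finite mapping class group. At a vertical end, the essential curves meet the fibre a bounded number of times in total.

Suppose that the slope is constant. It is not distinguished at both ends, so there is a vertical end at which it differs from the fibre. The number of curves is bounded there, and the conditions at the two ends bound the slope.

Suppose that the slope is not constant. Then it takes at most three values, each of which occurs with a bounded number of curves. If an end is not vertical, then the slope next to it is distinguished, and we are done. If both ends are vertical, suppose that all the slopes have length greater than $R$. The angles between consecutive slopes, and between the extreme slopes and the two fibres, are then $O(1/R)$. The two fibres make a fixed non-zero angle, so $R$ is bounded.
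\end{proof}

For a circular neck with monodromy $A$ we need a variant. Let $P_0$ be the closed set of parameters for which no level has norm zero. For a parameter in $P_0$, consider the slopes in the infinite cyclic cover. They form an $A$-invariant sequence, with one or two changes in each period, which runs from one eigendirection of $A$ to the other. The angle argument, applied to a period in which the slopes cross a bisector of the eigendirections, shows that some level has bounded norm after the coordinates are changed by a power of $A$.

Two such levels for the same parameter in $P_0$ are bounded in common coordinates. Indeed, up to one application of $A$, their slopes have bounded intersection number. We cover $P_0$ by small sets which use such levels, arranging that sets which meet do so in $P_0$. We cover the remaining parameters using levels of norm zero.

\subsection{Piecing the cuts together}

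\begin{proof}[Proof of Theorem~\ref{thm:models}]
We start with the last assertion. Let $x_0$ and $x_1$ be models of a splitting $S$, of size at most $n$.

\step{The square.} A triangulation of $M$ of bounded size is taken, by some homeomorphism, to one which is bounded with respect to our fixed decomposition of $M$. We may thus assume that $x_0$ is bounded in this sense, and that $x_1=\varphi(x_1')$ with $x_1'$ bounded. After an isotopy, $\varphi$ is adapted.

Choose bounded sweepouts of the compression bodies in $x_0$ and $x_1'$, which are piecewise geodesic in $C^+$ and piecewise linear elsewhere. The compression bodies of $S$ are unique up to isotopy, and any two of their spines are related by isotopies and edge slides. Hence the first sweepout and the image under $\varphi$ of the second are joined by a path of sweepouts of isotopic copies $N_s$ of $N$. This gives a family of copies of $S$ over a square, whose lateral sides are the chosen sweepouts. Along the bottom and the top, the surfaces degenerate to $\partial_-N_s$ and $\partial_+N_s$ with graphs attached. We smooth the family inside the square.

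\step{Tightening.} Suppose that $C\ne\emptyset$. The lateral surfaces have bounded $g_t$-area for large $t$, because $\varphi$ is adapted. Apply Lemma~\ref{lem:area} to the path $\partial N_s$, and apply the resulting isotopies to the sweepouts. The surfaces near the bottom and the top now have bounded area too. A second application, to a slightly smaller square, gives a family with bounded area in $C^+$.

Next, apply Lemma~\ref{lem:fibres} in each Seifert piece, to the vertical ends of the necks. We include the degenerate members of the family, choosing the fibres to miss their graphs. We also keep fixed a finite set of fibres in these ends which works along the lateral sides. The isotopy can then be switched on gradually near the lateral sides, so that these are unchanged. Finally, perturb the family to be generic.

\step{The complexes.} Using Lemma~\ref{lem:necks}, choose for each parameter a level of bounded norm in each neck; these levels also work for nearby parameters. For the degenerate members, apply the lemma to $\partial_\pm N_s$ and choose the levels transverse to the graphs. Cut off the square very close to the bottom and the top, and tile it finely. Assign to each brick these levels, together with the complex given by Lemma~\ref{lem:overlay}. We arrange that adjacent bricks use distinct levels.

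If the square is cut off close enough, then the complexes of adjacent bricks along the bottom miss some red meridian disc of the spine. For the random complexes this holds with probability close to one, and we add it to the conditions in Lemma~\ref{lem:overlay}. The same holds along the top, with blue discs.

Each simplex of the nerve now has a complex $X$, the union of those of its bricks. We claim that $\Gamma(X)$ is good. We may assume that $X$ is not conical. Then $S_X\cap X$ consists of a bounded number of arcs in the discs, and of curves of bounded norm in the tori. Hence $X$ defines a bounded frame, whose pieces are handlebodies and circle bundles. Proposition~\ref{prop:frames} applies to this frame.

We check the hypothesis of Lemma~\ref{lem:markings}. A bounded marking is determined up to bounded subdivision over the faces which are discs. On a level of a non-circular neck, two different distinguished slopes are bounded in every bounded triangulation of $(M,X)$, so two markings differ by a bounded map. In a circular neck they may also differ by a power of $A$. This power is bounded if the surface meets the levels. If it does not, the intermediate powers give the required sequence of markings. This proves the claim.

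\step{Conclusion.} Along the left side, the surfaces and the complexes are jointly bounded. Hence this side carries a walk which starts at a red disc, passes through bounded models equivalent to $x_0$, and ends at a blue disc. Its weight is the class of $x_0$. Since $\varphi$ is adapted, the right side likewise carries a walk whose weight is the class of $x_1$. The bottom carries a walk through red discs, and the top a walk through blue discs; both have weight zero. By Lemma~\ref{lem:gluing}, $x_0$ and $x_1$ are equal in $Q_b$ for some bounded $b$.

\step{The other assertions.} For an arbitrary splitting of $N$, apply the same construction to a single sweepout. Its two ends have bounded area, and we get a walk from a red disc to a blue disc whose models are bounded. This walk contains a model, or an edge which is a weak reduction.

For an incompressible surface there are no discs. Applying the construction to a single representative, of bounded area in $C^+$, gives a non-empty graph, and hence a bounded model. Applying it to the path from $x_0$ to $\varphi(x_1')$ gives a path of bounded models from $x_0$ to $x_1$.
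\end{proof}

\section{The classification algorithm}\label{sec:algorithm}

\subsection{Outline}

The main step is the following statement, which we prove by induction on the genus.

\begin{theorem}\label{thm:irreducible}
Let $N$ be a connected irreducible $3$-manifold with incompressible, possibly empty, boundary. There are algorithms which decide whether two splittings of $N$ are equivalent, and which list the finitely many equivalence classes of splittings of a given genus.
\end{theorem}

Section~\ref{sec:generic} treats the case where $N$ is not exceptional, and Section~\ref{sec:exceptional} the remaining one. Section~\ref{sec:sums} deduces the theorem of the introduction.

\subsection{The inductive step}\label{sec:generic}

Assume that $N$ is not exceptional, and that Theorem~\ref{thm:irreducible} holds for all manifolds in genus less than $g$. A splitting which does not compress to both sides is the trivial splitting of a product, and we set these aside. All other splittings have genus at least two.

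Attach to each component of $\partial N$ a \emph{cap}, that is, an irreducible, atoroidal and anannular manifold with that component as its incompressible boundary. Caps exist by \cite{Myers}, and their mapping class groups are finite and computable; see \cite[Section 2.5]{Baroni}. The result is a closed irreducible manifold $M$ which is not exceptional.

\step{A finite graph.} Given an integer $b$, we build a finite graph $G_b$ with vertices of two kinds.
\begin{itemize}
\item A model of size at most $b$ of a splitting of $N$ of genus $g$, regarded as an abstract triangulated pair.
\item A model of size at most $b$ of $F\cup\partial N$, where $F$ is the surface of an admissible reduced cut of some splitting of genus $g$. It comes with the integer $k$, and with the equivalence class of the label in each component of $N$ cut along $F$.
\end{itemize}
These components are irreducible with incompressible boundary, and the labels have genus less than $g$. By induction, we can list the possible labels and compare them.

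Every vertex also records the isotopy classes of identifications of its caps with the standard ones. This is a finite amount of data. For vertices of the first kind it makes sense because the splitting determines its compression bodies up to isotopy. Each vertex now determines an equivalence class of splittings of $N$, by amalgamation if it is of the second kind.

We add the following edges.
\begin{enumerate}
\item Join two vertices if their models are isomorphic, or differ by a subdivision, a simplicial surgery or the deletion of a sphere, and if the induced homeomorphism matches the remaining data.
\item Join two vertices of the second kind if they differ by a transfer, or if they are the faces of a double cut which has a model of size at most $b$.
\item For each vertex of the first kind and each weak reduction whose discs are subcomplexes, compute once and for all a reduced cut obtained by descents, together with a model of it. Join the two vertices if this model has size at most $b$.
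\end{enumerate}
All these edges can be computed, and they preserve the equivalence class of the splitting.

\step{Deciding equivalence.} Suppose that we are given two splittings, with models of size at most $n$. Let $b_1$ be the bound from the second part of Theorem~\ref{thm:models}. Let $b_2\ge b_1$ bound the models chosen in the third type of edge for vertices of size at most $b_1$. We also take $b_2$ so large that every incompressible surface of genus at most $4g$ has a model of size at most $b_2$. Let $b\ge b_2$ be the bound from the first part of Theorem~\ref{thm:models}, for genus $4g$ and size $b_2$.

We claim that, if the two splittings are equivalent, then they lie in the same component of $G_b$. Extend an equivalence by the identity on the caps, and use it to regard both as models of one surface $S$. They are equal in $Q_{b_1}$, so they are joined by a chain of models and weak reductions. Consecutive models are joined by edges of the first type.

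Consider a maximal run of weak reductions in this chain. At each of its ends, an edge of the third type leads from a model to a reduced cut. By Proposition~\ref{prop:cuts}, these two reduced cuts are joined by transfers and by incompressible double cuts. The surfaces of each double cut, together with $\partial N$, have genus at most $4g$. They therefore have a model of size at most $b_2$, which gives an edge of the second type. Transfers likewise give edges of the second type.

Consecutive edges may use different models of the cut which they share. These are joined by a path of models of size at most $b$. Carrying the labels along this path gives edges of the first type. This proves the claim, and shows that equivalence can be decided.

\step{Listing the classes.} By Theorem~\ref{thm:models}, every splitting of genus $g$ has a bounded model or a weak reduction. In the second case it has an admissible reduced cut, whose surface has a bounded model. Hence every equivalence class is represented in $G_b$ for some bounded $b$. We remove the repetitions using the decision algorithm.

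\subsection{Exceptional manifolds}\label{sec:exceptional}

The splittings of $S^3$ and of lens spaces are stabilisations of those of genus zero or one \cite{WaldhausenS3,BonahonOtal}. Splittings of genus one are classified by their gluing matrices. After one stabilisation their sides can be exchanged by an isotopy, so in higher genus there is only one class.

There are six closed orientable flat manifolds. They are Haken, so each has finitely many classes of splittings in each genus \cite{Johannson}. We show that their unstabilised splittings have bounded genus. Each of these manifolds is swept out by parallel tori, apart from at most two Klein bottles.

\step{Strongly irreducible splittings.} We argue as in \cite{CS}. Move the splitting through a generic sweepout, and consider the curves in transverse tori which are trivial in the torus and essential in the splitting. Innermost ones bound discs on the lower or on the upper side. The first possibility occurs at the beginning of the sweepout, and the second at the end. Both are open conditions, and by strong irreducibility they never occur together. Hence at some time there are no such curves.

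The pair of pants around an ordinary saddle has a boundary curve which is trivial in the torus. At that time, this curve is also trivial in the splitting. All the negative Euler characteristic therefore comes from the one non-generic level, and the genus is bounded.

\step{Weakly reducible splittings.} An unstabilised weakly reducible splitting has a reduced cut whose surface is a non-empty union of parallel tori. The complementary regions are copies of $T^2\times I$ and $K\tilde\times I$. Their labels are unstabilised, and so have bounded genus \cite{ST,Schultens}. The label of a product region has both boundary tori on the same side, so it has genus two.

If there were more than three regions, then two product regions would be adjacent along a single torus. Amalgamating them would give a genus-three splitting of $T^2\times I$, which is stabilised \cite{ST}. Hence there are at most three regions, and the genus is bounded.

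\medskip
Each flat manifold thus has finitely many classes of unstabilised splittings. By the Reidemeister--Singer theorem, it has a single class in every sufficiently large genus. A finite table records this genus, and one representative of each class below it. The class of a given splitting is then found by searching for an equivalence with the entries of the table. This completes the proof of Theorem~\ref{thm:irreducible}.

\subsection{Connected sums}\label{sec:sums}

Let $S$ be a splitting of an arbitrary closed manifold. Choose a system of spheres which cuts the manifold into punctured irreducible manifolds, and align it with $S$ using Theorem~\ref{thm:haken}. This expresses $S$ as a connected sum of splittings of the irreducible summands, standard splittings of copies of $S^2\times S^1$, and bubbles.

Consider the unordered list of the equivalence classes of these summands, modulo transfers of bubbles. It determines the equivalence class of $S$, because the connected sum of oriented splittings is well defined. By the second part of Theorem~\ref{thm:haken}, it does not depend on the alignment. It does not depend on the spheres either. Indeed, any two such systems are joined, by the usual surgeries, through systems in which consecutive terms are disjoint. Two disjoint systems can be aligned simultaneously, and adding spheres to a system only splits off splittings of $S^3$.

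Hence two splittings are equivalent if and only if their lists are related by transfers. For a given manifold and genus there are finitely many lists. By Theorem~\ref{thm:irreducible} we can enumerate them and compute the effect of the transfers. This proves the theorem stated in the introduction. \qed

\end{document}
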